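# Meson masses from sums over surfaces on the plane: a proof of the 't Hooft equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1974, 't Hooft argued that two-dimensional $\mathrm U(N)$ Yang–Mills theory coupled to quarks has, as $N\to\infty$, the spectrum of an open string: a discrete tower of mesons whose squared masses are the eigenvalues of a singular integral operator. We derive this spectrum from lattice gauge theory with dynamical Wilson quarks. At $N=\infty$, the two-point function of the quark current is a sum over discs with a fluctuating boundary. For every coupling and all positive quark masses, we prove that this sum has a rotation covariant continuum limit, and we compute the limit exactly. Consequences include a mass gap, the absence of a quark–antiquark continuum, and a linear Regge trajectory.

## 1 Introduction

### 1.1 Yang–Mills theory, strings and mesons

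Park, Pfeffer, Sheffield and Yu [PPSY] express the Wilson loop expectations of planar Yang–Mills theory as signed sums over surfaces spanning the loops. As $N\to\infty$ only discs survive, and their sum is the *master field* $\Phi$. Lattice surface sums in higher dimensions appear in [Cha19, CPS23].

In these results the boundary of the surface is prescribed. The physical motivation for gauge-string duality concerns surfaces whose boundary is itself summed over. The boundary is then the worldline of a quark, and the surface is the worldsheet of a string joining it to an antiquark. The duality predicts that the particles of the theory are the vibration modes of this string. Their masses should be discrete, with $M_n^2\sim2\pi\sigma n$, where $\sigma$ is the string tension.

The standard evidence for this prediction is 't Hooft's solution of large-$N$ quantum chromodynamics (QCD) in two dimensions [tH74]. He summed Feynman diagrams in a light-cone gauge, using a prescription for the infrared singularity of the gluon propagator. To our knowledge, his answer has not previously been deduced rigorously from a lattice definition of the theory. That is the purpose of this paper.

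### 1.2 The main theorem: the spectrum of the string

Fix a 't Hooft coupling $\lambda>0$ and quark masses $m_1,m_2>0$. We normalize $\lambda$ so that a simple loop of area $A$ has $\Phi=e^{-\lambda A/2}$. Thus $\sigma=\lambda/2$.

The **'t Hooft operator** $H$ is the self-adjoint operator on $L^2(0,1)$ associated with the form

$$
\mathfrak q(\phi)=\int_0^1\Big(\frac{m_1^2}{x}+\frac{m_2^2}{1-x}\Big)|\phi|^2dx+\frac{\lambda}{2\pi}\int_0^1\!\!\int_0^1\frac{|\phi(x)-\phi(x')|^2}{(x-x')^2}\,dx\,dx'
\tag{1.1}
$$

on the domain $\{\mathfrak q<\infty\}$. It has compact resolvent. Let $(\phi_n)_{n\ge0}$ be a real orthonormal eigenbasis, with eigenvalues $M_0^2\le M_1^2\le\cdots$, and put $c_n=\int_0^1\phi_n$. The equation $H\phi=M^2\phi$ is the *'t Hooft equation*.

**Theorem 1.1.** *Let $\lambda,m_1,m_2>0$. Consider two-dimensional $\mathrm U(N)$ lattice gauge theory with heat kernel action and two flavors of dynamical Wilson quarks, of masses $m_1,m_2$. Let $N$ and the volume tend to infinity, and then let the mesh tend to zero. The two-point function of the flavor-changing chiral current, divided by $N$, converges as a distribution on $\mathbb C\setminus\{0\}$ to*

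$$
\mathcal C(z)=\frac1{8\pi^2}\,\frac z{\bar z}\,\sum_{n\ge0}c_n^2\,M_n^2\,K_2(M_n|z|),
\tag{1.2}
$$

*where $K_2$ is the modified Bessel function. The limit is the same on the square lattice and on every lattice of congruent parallel rhombi.*

The precise statement is Theorem 2.1. Writing $z=t+iy$, formula (1.2) is the restriction of $\frac1{8\pi^2}(\partial_t+i\partial_y)^2\sum_n c_n^2K_0(M_n|z|)$. The Fourier transform of this distribution at $k\in\mathbb C$ is

$$
-\frac{k^2}{4\pi}\sum_n\frac{c_n^2}{|k|^2+M_n^2}=-\frac{k^2}{4\pi}\big\langle 1,(H+|k|^2)^{-1}1\big\rangle .
\tag{1.3}
$$

For free quarks, the corresponding spectral measure has a density on $[(m_1+m_2)^2,\infty)$. Any positive coupling removes this continuum entirely.

**Corollary 1.2.** *The continuum limit has the following properties.*

1. *(Confinement.) Its spectral measure $\frac1{4\pi}\sum_n c_n^2\delta_{M_n^2}$ is discrete and has infinitely many atoms. If $m_1\ne m_2$, every eigenvalue of $H$ is an atom. If $m_1=m_2$, the atoms correspond to the eigenfunctions symmetric about $x=1/2$.*
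2. *(Mass gap.) Its exponential decay rate is exactly $M_0$, and $M_0>m_1+m_2$.*
3. *(Regge trajectory.) The eigenvalues are simple, and $M_n^2\sim2\pi\sigma n$.*
4. *(Asymptotic freedom.) As $z\to0$, $\mathcal C(z)\sim1/(4\pi^2\bar z^2)$, the value for free massless quarks.*

We treat this one two-point function, and we take $N\to\infty$ before the continuum limit. Section 8 lists what is left open.

### 1.3 Relation to earlier work

*The 't Hooft model.* Formula (1.3) was predicted by 't Hooft [tH74] and by Callan, Coote and Gross [CCG76]. The infrared prescription matters: Wu [Wu77] used another one and obtained a different equation. Bars and Green [BG78] summed the diagrams in axial gauge. The gap equation and the ladder operator of Section 5 are theirs, as is the idea of recovering 't Hooft's equation at infinite momentum. Their argument for Lorentz invariance is formal. Jia, Liang, Li and Xiong [JLLX17] confirm the invariance numerically and describe a proof as an outstanding challenge. For a loop-space approach see [Str81], and for formal and numerical lattice studies see [CP18, KNN02, GGKO16]. The operator $H$, taken as given, is studied in [FT77, FLZ09].

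*Rigorous two-dimensional gauge theory.* The master field was constructed on the plane in [AS12, Lév17], and recently in higher genus in [Dah26]. These works concern the theory without matter. The non-abelian Yang–Mills–Higgs measure on a torus, for a fixed group, is constructed in [BCHZ26].

*Methods.* Our expansion in non-crossing chords is an operator-valued relative of the one in [PPSY, §5.1]. The idea of obtaining rotation invariance from a family of rhombic lattices is borrowed from [DKKMO20], where it is used for percolation models by very different means.

### 1.4 Basic notation

- We identify $\mathbb R^2$ with $\mathbb C$ by $z=t+iy$, and write $z\cdot w$ for the Euclidean product.
- We put $\langle p\rangle=\sqrt{1+p^2}$ and $\operatorname{sgn}0=0$.
- The matrix units of $M_2=M_2(\mathbb C)$ are $E_{ij}$. We put $\sigma_1=E_{12}+E_{21}$ and $\sigma_3=E_{11}-E_{22}$. The trace $\operatorname{tr}$ on $M_2$ is unnormalized.
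- The constants $c,C>0$ may change from line to line.

### 1.5 Background: the master field and free probability

Give $\mathfrak u(N)$ the inner product $N\operatorname{Tr}X^*Y$, and let $p_s$ be the density of Brownian motion on $\mathrm U(N)$ at time $s$. The Yang–Mills measure $\mu_{\rm YM}$ on a finite planar graph has density $\prod_Fp_{\lambda|F|}(\operatorname{hol}\partial F)$ with respect to Haar measure on the edges, where $F$ runs over bounded faces. The lassos determined by a spanning tree have independent holonomies with densities $p_{\lambda|F|}$; see [PPSY, §1.5]. We use three further known facts.

**(B1)** [Bia97a, Bia97b] Independent Brownian motions on $\mathrm U(N)$ converge in expected $*$-moments to freely independent free unitary Brownian motions. At time $s$ these satisfy
$$\tau(u_s)=e^{-s/2},\qquad \tau(u_s^2)=e^{-s}(1-s),\qquad \|u_s-1\|\le C\sqrt s.$$
A product of free copies of $u_s$ and $u_{s'}$ has the law of $u_{s+s'}$. In particular, $\Phi(\ell)=\lim_N\mathbb E\frac1N\operatorname{Tr}\operatorname{hol}(\ell)$ exists for every lattice loop $\ell$.

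**(B2)** [BGL14, §§5.4–5.5] A real $1$-Lipschitz function $F$ of independent Brownian motions on $\mathrm U(N)$ at time $s$ satisfies $\mathbb Ee^{\theta(F-\mathbb EF)}\le e^{s\theta^2/2}$. The normalized trace of a word of length $k$ is $(k/N)$-Lipschitz.

**(B3)** [Spe98] Let $\mathsf E:\mathcal N\to\mathcal B$ be a trace-preserving conditional expectation of finite von Neumann algebras. For $X_j\in\mathcal N$ and $b_j\in\mathcal B$, the moment $\mathsf E[b_0X_1b_1\cdots X_nb_n]$ is the sum of cumulants $\kappa_\pi$ over non-crossing partitions $\pi$. If each $X_j$ belongs to one of a family of subalgebras that are free over $\mathcal B$, then $\kappa_\pi=0$ unless each block stays within one subalgebra. By Möbius inversion, $\kappa_\pi$ is a linear combination of nested expectations whose coefficients have total modulus at most $16^n$. Since $\mathsf E$ contracts $L^1$ and $L^\infty$, it follows that for every $i$,

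$$
\|\kappa_\pi\|_1\le16^n\|b_i\|_1\prod_{j\ne i}\|b_j\|\prod_j\|X_j\|.
\tag{1.4}
$$

## 2 Overview of the main result

### 2.1 Statement of the main result

Let $\xi_0,\xi_1$ be non-parallel unit complex numbers, and let $a>0$. Put

$$
\mathbb L=\{z:z\cdot\xi_0,\ z\cdot\xi_1\in a\mathbb Z\},\qquad |z|_\infty=\max_\mu|z\cdot\xi_\mu|,\qquad\Lambda_s=\{z\in\mathbb L:|z|_\infty\le s\}.
$$

The edges of $\mathbb L$ are the steps $\pm e_\mu$, where $e_\mu\cdot\xi_\nu=a\delta_{\mu\nu}$. Let $A_a$ be the area of a face. The square lattice is the case $(\xi_0,\xi_1)=(1,i)$.

Given unitaries $U$ on the edges, let $T_\mu\psi(z)=U(z,z+e_\mu)\psi(z+e_\mu)$. The **Wilson–Dirac operator** is $D=(2-W)/a$, where

$$
W=\sum_{\mu=0,1}\big(\Pi_\mu^-T_\mu+\Pi_\mu^+T_\mu^*\big),\qquad\Pi^\pm_\mu=\frac{1\pm\gamma(\xi_\mu)}2,\qquad\gamma(\xi)=\begin{pmatrix}0&\xi\\ \bar\xi&0\end{pmatrix}.
$$

Let $D_\Lambda$ be its compression to $\Lambda\subset\mathbb L$. Both summands of $W$ are unitary, so $\|W\|\le2$ and $\operatorname{Re}D_\Lambda\ge0$. Thus, for $\operatorname{Re}m>0$,

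$$
\|(D_\Lambda+m)^{-1}\|\le\frac1{\operatorname{Re}m},\qquad(D_\Lambda+m)^{-1}=a\sum_{k\ge0}\frac{W_\Lambda^k}{(2+am)^{k+1}} .
\tag{2.1}
$$

We also have $D_\Lambda^*=\sigma_3D_\Lambda\sigma_3$. For finite $\Lambda$ and $m>0$, the determinant of $D_\Lambda+m$ is therefore real and nonzero. It is positive, by continuity from large $m$.

**Lattice QCD** on $\Lambda=\Lambda_s$ is the probability measure proportional to
$$\det(D_\Lambda+m_1)\det(D_\Lambda+m_2)\,d\mu_{\rm YM}.$$
With $S_i(z,w)=A_a^{-1}(D_\Lambda+m_i)^{-1}_{z,w}$ and $\Gamma=E_{21}$, define

$$
C_{N,s,a}(z)=-\frac1{N|\Lambda|}\sum_{w:\ w,w+z\in\Lambda}\mathbb E_{\rm QCD}\operatorname{Tr}\big[\Gamma S_1(w+z,w)\,\Gamma S_2(w,w+z)\big].
$$

In Grassmann notation, this is the spatial average of $\frac1N\langle\bar\psi_2\Gamma\psi_1(w+z)\,\bar\psi_1\Gamma\psi_2(w)\rangle$. For a function $C$ on $\mathbb L$ and a test function $f$, we write $C(f)=A_a\sum_zf(z)C(z)$.

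**Theorem 2.1.** *Let $\lambda,m_1,m_2>0$, and let $\xi_0,\xi_1$ be as above.*

1. *For each $a$ and $z$, the joint limit $C_a(z)=\lim_{N,s\to\infty}C_{N,s,a}(z)$ exists.*
2. *For each $f\in C_c^\infty(\mathbb C\setminus\{0\})$, we have $\lim_{a\to0}C_a(f)=\int f\mathcal C$, with $\mathcal C$ given by (1.2).*

We will need a second expression for $\mathfrak q$. If $\phi$ is extended by zero to $\mathbb R$, then

$$
\mathfrak q(\phi)=\int_0^1\mathcal V|\phi|^2+\frac\lambda{2\pi}\iint_{\mathbb R^2}\frac{|\phi(x)-\phi(x')|^2}{(x-x')^2},\qquad\mathcal V(x)=\frac{m_1^2-\lambda/\pi}x+\frac{m_2^2-\lambda/\pi}{1-x}.
\tag{2.2}
$$

The second term equals $\lambda\langle\phi,|\nabla|\phi\rangle$. It is the form (1.1) with $m_i^2=\lambda/\pi$, so it is comparable to $\mathfrak q$. Hence the form domain is the space of $H^{1/2}(\mathbb R)$ functions supported in $[0,1]$. This space does not depend on the masses, embeds compactly in $L^2$, and contains $C_c^\infty(0,1)$ as a dense subspace.

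### 2.2 An outline of the proof

*Step 1: Pass to the master field.* The determinants tilt the measure by $e^{O(N|\Lambda|)}$, while large deviations cost $e^{-cN^2|\Lambda|}$. So $C_a$ is a sum of the master field over quark loops.

*Step 2: Expand in planar diagrams.* Perturbation theory in a linear potential is not uniformly controlled at long distances. We use instead a stationary field that agrees exactly with the master field on strips of width $R$. For masses much larger than $\lambda R$, its planar expansion converges uniformly in $a$.

*Step 3: Sum the diagrams and remove the cutoff.* The limiting diagrams sum to a cut-off Bars–Green resolvent. Analytic continuation lowers the mass threshold to one independent of $R$. We can then let $R\to\infty$.

*Step 4: Exchange the two lattice directions.* Step 3 gives an answer in the frame attached to $\xi_0$, and this answer does not depend on $\xi_1$. The model is symmetric in $\xi_0$ and $\xi_1$, and the angle between them is arbitrary. This proves rotation covariance.

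*Step 5: Pass to infinite momentum.* By covariance, the spectral measure can be computed at arbitrarily large momentum. There the Bars–Green form converges to $\mathfrak q$. A second analytic continuation reaches all positive masses.

## 3 The large-$N$ limit as a sum over surfaces

### 3.1 Removing the determinants

For a lattice path $\ell$, let $\Pi_\ell$ be the ordered product of the matrices $\Pi_\mu^\mp$ over its steps $\pm e_\mu$.

**Proposition 3.1.** *Theorem 2.1(1) holds, with*

$$
C_a(z)=-\frac{a^2}{A_a^2}\sum_{k,l\ge0}\frac{\sum_{\ell,\ell'}\operatorname{tr}[\Gamma\Pi_\ell\Gamma\Pi_{\ell'}]\,\Phi(\ell\ell')}{(2+am_1)^{k+1}(2+am_2)^{l+1}}.
\tag{3.1}
$$

*The inner sum is over paths $\ell$ from $z$ to $0$ with $k$ steps and paths $\ell'$ from $0$ to $z$ with $l$ steps.*

Inserting the formula for $\Phi$ from [PPSY] makes (3.1) a signed sum over discs with free boundary.

*Proof.* Expand both propagators by (2.1). Since $\|W_\Lambda\|\le2$, the error from truncating to $k,l\le k_0$ tends to zero as $k_0\to\infty$, uniformly in $U,N,s$. Up to a negligible boundary term, the truncated observable is $|\Lambda|^{-1}\sum_wF_w$. Here $F_w$ is the translate by $w$ of a fixed linear combination of normalized traces of loops in a fixed box.

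Split the points $w$ into a bounded number of classes, so that the boxes within a class are disjoint. Choosing a spanning tree that contains a spanning tree of each box shows that the $F_w$ in one class are independent under $\mu_{\rm YM}$. By (B2) and Hölder's inequality,

$$
\mu_{\rm YM}\Big(\Big|\sum_w(F_w-\mathbb E_{\rm YM}F_w)\Big|>\varepsilon|\Lambda|\Big)\le4e^{-c\varepsilon^2N^2|\Lambda|}.
$$

The singular values of $D_\Lambda+m_i$ lie in $[m_i,m_i+4/a]$. So the QCD measure has density at most $e^{CN|\Lambda|}$ with respect to $\mu_{\rm YM}$. The event above therefore has vanishing QCD probability as $N\to\infty$, uniformly in $s$. Finally, $\mathbb E_{\rm YM}F_w$ converges by (B1). ∎

The series (3.1) defines $C_a$ as a holomorphic function on $\{\operatorname{Re}m_1,\operatorname{Re}m_2>0\}$.

We record the symmetries of $C_a=C_a^{\xi_0,\xi_1}$. The lattice and the operator $W$ are unchanged if we exchange $\xi_0,\xi_1$ or change the sign of either. Rotating both by a unit complex number $\xi$ conjugates the spin matrices by $\operatorname{diag}(\xi,1)$. The correlator involves only the product of the $(1,2)$ spin entries of the two propagators. Hence

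$$
C_a^{\xi_0,\xi_1}=C_a^{\xi_1,\xi_0}=C_a^{\xi_0,-\xi_1},\qquad C_a^{\xi\xi_0,\xi\xi_1}(\xi z)=\xi^2C_a^{\xi_0,\xi_1}(z).
\tag{3.2}
$$

Until Section 6 we take $\xi_0=1$ and $\xi_1=e^{i\alpha}$ with $0<\alpha<\pi$. Constants may depend on $\alpha$. A site then has a *row* $t\in a\mathbb Z$ and a position $\tilde y=y+t\cot\alpha\in b\mathbb Z$, where $b=a/\sin\alpha$. We have $A_a=ab$, and we abbreviate $\Pi^\pm=\Pi_0^\pm=(1\pm\sigma_1)/2$.

### 3.2 A stationary version of the master field

A *field* assigns to the oriented edges of $\mathbb L$ unitaries in a tracial von Neumann algebra $(\mathcal A,\tau)$, with reversed edges receiving inverses. It is *exact on $\Lambda_s$* if $\tau(\operatorname{hol}\ell)=\Phi(\ell)$ for every loop $\ell$ in $\Lambda_s$.

**Definition 3.2.** Let $R>0$ and $r=\lceil R/b\rceil$. Let $(g_{t,j})_{t\in a\mathbb Z,\,j\in\mathbb Z}$ be free copies of $u_{\lambda ab/2}$. The **$R$-field** assigns $1$ to every edge within a row. To the edge from $(t,jb)$ to $(t+a,jb)$ it assigns
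$$U_t(jb)=g_{t,j}\,g_{t,j-1}\cdots g_{t,j-r+1}.$$

**Lemma 3.3.** *The $R$-field is exact on $\Lambda_s$ whenever $s\le\frac R2\sin\alpha$.*

*Proof.* Such a box has at most $r$ faces per row. By stationarity we may work in the columns $0\le j\le r$. By (B1), it suffices to prove the corresponding statement at finite $N$, with independent Brownian motions $g_{t,j}$.

Fix a row and drop the index $t$. For $1\le j\le r$, the face holonomy is

$$
U(jb)\,U((j-1)b)^{-1}=g_j\,Y_j\big(Z_jg_{j-r}^{-1}Z_j^{-1}\big)Y_j^{-1},
$$

where $Y_j=g_{j-1}\cdots g_1$ and $Z_j=g_0g_{-1}\cdots g_{j-r+1}$. Reveal $g_0,g_{-1},\dots$ in that order. The heat kernel is invariant under inversion and conjugation, so the bracketed factors are independent with density $p_{\lambda ab/2}$. Conditionally on $g_1,\dots,g_r$, this remains true after conjugation by the $Y_j$. Thus the face holonomies are independent with density $p_{\lambda ab}$.

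Now apply the gauge transformation that is constant on rows, equals $1$ on the first row of the box, and trivializes the edges of column $0$. It conjugates the face holonomies of each row by a function of the earlier rows, which preserves their joint law. The result is $\mu_{\rm YM}$ in a tree gauge. ∎

For any field, $D$ acts on $\ell^2(\mathbb L;L^2(M_2\otimes\mathcal A))$, where each site has weight $A_a$. Put $\delta=A_a^{-1}\mathbf 1_{\{0\}}$ and $u_{\Lambda,m}=(D_\Lambda+m)^{-1}\delta$. The correlator of the field in $\Lambda$ is

$$
C^\Lambda(z)=-\operatorname{tr}\otimes\tau\big[\Gamma\,u_{\Lambda,m_1}(z)\,\Gamma\,\sigma_3u_{\Lambda,\bar m_2}(z)^*\sigma_3\big].
\tag{3.3}
$$

By (2.1), both $C^\Lambda(z)$ and $\|u_{\Lambda,m}(z)\|_2$ depend only on the traces of loops in $\Lambda$. If $C^{\Lambda_s}$ is computed in a field exact on $\Lambda_s$, it tends to $C_a$ as $s\to\infty$. We write $C_{a,R}$ for $C^{\mathbb L}$ in the $R$-field.

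## 4 The planar expansion

### 4.1 The free propagator

Let $\mathcal N=M_2\otimes(\mathcal A\rtimes\mathbb Z)$, where $\mathbb Z$ acts by $g_{t,j}\mapsto g_{t,j+1}$. Concretely, $\mathcal N$ consists of the bounded matrices $Z(\tilde y,\tilde y')$ with entries in $M_2\otimes\mathcal A$ that are covariant under this shift. We use the trace
$$\mathcal T(Z)=b^{-1}\operatorname{tr}\otimes\tau\,[Z(0,0)].$$
Applying $\tau$ entrywise gives a conditional expectation onto the algebra $\mathcal B$ of translation invariant matrices with entries in $M_2$. We identify an element of $\mathcal B$ with its Fourier symbol, a $2\pi/b$-periodic function of $p$. On $\mathcal B$ we have $\mathcal T=\int_{-\pi/b}^{\pi/b}\frac{dp}{2\pi}\operatorname{tr}$.

The diagonal matrices $X_t=U_t-1$ lie in $\mathcal N$. Those belonging to different rows are free over $\mathcal B$. By (B1), for small $a$,

$$
\|X_t\|\le C\sqrt{a\lambda R},\qquad\mathsf EX_t=e^{-a\lambda rb/4}-1 .
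\tag{4.1}
$$

Let $S(t,t')\in\mathcal N$ be $a^{-1}$ times the block of $(D+m)^{-1}$ between rows $t$ and $t'$. Let $D_0$ be the operator with $U\equiv1$, and let $s_a(t-t',p)$ be the symbol of the corresponding block. For $m>0$ put

$$
h(p)=p\sigma_3+m\sigma_1,\quad\omega^0=\sqrt{p^2+m^2},\quad Q^0=h/\omega^0,\quad g(t,p)=\tfrac12e^{-\omega^0|t|}(Q^0+\operatorname{sgn}t).
$$

Thus $g$ is the decaying fundamental solution of $\partial_t+h$.

**Lemma 4.1.** *If $am\le1$ and $|p|\le\pi/b$, then, with constants depending only on $\alpha$,*

$$
\|s_a(t,p)\|\le Ce^{-c(m+|p|)|t|},\qquad\|s_a(t,\cdot)\|_1\le\frac{Ce^{-cm|t|}}{|t|+a}.
\tag{4.2}
$$

*As $a\to0$, uniformly for $t\in a\mathbb Z$ and $p$ in bounded sets,*

$$
s_a(t,p)=e^{-ipt\cot\alpha}g(t,p)\sigma_1+\tfrac12\mathbf 1_{t=0}+o(1).
\tag{4.3}
$$

*Proof.* Let $k=pb$, let $k_0$ be dual to $t/a$, and put
$$w=2-\cos k+am+i\cos\alpha\sin k=|w|e^{i\varphi}.$$
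The symbol of $a(D_0+m)$ is $\operatorname{Re}w-\cos k_0+i\sigma_1\sin k_0+i\gamma(\xi_1)\sin k$. Its determinant is $2|w|(\cosh E-\cos(k_0+\varphi))$, where $E>0$ is defined by

$$
2|w|(\cosh E-1)=(|w|-1)^2+\sin^2\alpha\,\sin^2k .
$$

The reciprocal of the determinant has Fourier coefficients $d_j=e^{-E|j|-ij\varphi}/(2|w|\sinh E)$. Multiplying by the adjugate gives

$$
s_a(ja,p)=\big(\operatorname{Re}w-1-i\gamma(\xi_1)\sin k\big)d_j+\Pi^+(d_j-d_{j+1})+\Pi^-(d_j-d_{j-1}).
$$

Here $E\asymp am+|k|$, and $\varphi$, $\sin k$ and $\operatorname{Re}w-1$ are all $O(E)$. This gives the first bound in (4.2), and the second follows by integration.

For bounded $p$ we have $E/a\to\omega^0$ and $\varphi/a\to p\cot\alpha$. After factoring out $e^{-\omega^0|t|-ipt\cot\alpha}/(2\omega^0)$, the first term tends to $h\sigma_1-ip\sigma_1\cot\alpha$. The other two together give $ip\sigma_1\cot\alpha+\omega^0(\sigma_1\operatorname{sgn}j+\mathbf 1_{j=0})+o(1)$. This proves (4.3). ∎

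### 4.2 Convergence uniformly in the mesh

Let $S^P=e^{iP\tilde y}Se^{-iP\tilde y}$. This conjugation fixes $X_t$ and replaces $s_a(t,p)$ by $s_a(t,p-P)$.

**Proposition 4.2.** *For each $R$ there is $m(R)$ such that the following holds for real $m_1,m_2\ge m(R)$ and small $a$. Let $k\le4$, let $Z_1,\dots,Z_k\in\mathcal B$ have norm at most one, and let $T_0,\dots,T_k=T_0$ be rows. Put $d=\max_j|T_j-T_{j-1}|$. Then*

$$
\Big|\mathcal T\Big[\prod_{j=1}^kZ_j\,S^{P_j}(T_{j-1},T_j)\Big]\Big|\le\frac{Ce^{-cd}}{d+a},
\tag{4.4}
$$

*uniformly in $a$ and the $P_j$. Each propagator may have either mass.*

*Proof.* Replace $D$ by $D_0+\zeta(D-D_0)$. This operator has nonnegative real part for $\zeta\in[0,1]$, so the trace is analytic in $\zeta$ near that interval. It suffices to bound its $n$th Taylor coefficient at $0$ by $2^{-n}$ times the right side of (4.4).

That coefficient is a sum of traces around a loop, on which free propagators alternate with the $k$ marked points $Z_j$ and with $n$ *vertices*. A vertex has a time $s\in a\mathbb Z$ and one of two types:

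- Type $+$ is the factor $\Pi^-X_s$. It is attached to row $s$ on the left and to row $s+a$ on the right.
- Type $-$ is the factor $\Pi^+X_s^*$. It is attached to row $s+a$ on the left and to row $s$ on the right.

Expand by (B3). The times must be constant on each block of the partition $\pi$. There are at most $C^n$ choices of $\pi$, of the types, and of the distribution of the vertices between the marked points.

Let $m=\min(m_1,m_2)$, and let $t_j$ be the time arguments of the free propagators. Between some two consecutive marked points there are at most $n+1$ propagators with $\sum(|t_j|+a)\ge d+a$. One of them has $|t_j|+a\ge(d+a)/(n+1)$, and we put it in $L^1$. The singleton blocks are scalars of size $O(a\lambda R)$. We remove them and apply (1.4), (4.1) and (4.2). The term is then at most

$$
C^{n+1}\,\frac{e^{-cmd}}{d+a}\,\prod_je^{-cm|t_j|}\prod_{\beta\in\pi}(a\lambda R)^{\max(1,|\beta|/2)},
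$$

where $c,C$ depend only on $\alpha$.

Order the blocks by their first vertices. The first vertex of a block is joined by a free propagator to a marked point or to an earlier block. Summing over the times of the blocks in reverse order therefore costs $C/(am)$ per block.

Suppose $\varrho=(\lambda R/m)^{1/2}\le1$. Up to constants, a singleton contributes $\varrho^2\le\varrho$, and a block of size $l\ge2$ contributes

$$
\frac{(a\lambda R)^{l/2}}{am}=\varrho^l(am)^{(l-2)/2}.
\tag{4.5}
$$

The coefficient is thus at most $C(C\varrho)^ne^{-cmd}/(d+a)$. Choose $m(R)$ so that $C\varrho\le1/2$. ∎

### 4.3 Bounds for all masses

The next proposition has no restriction on the size of the masses. It justifies both analytic continuations and the removal of the cutoff.

**Proposition 4.3.** *Let $f\in C_c^\infty(\mathbb C\setminus\{0\})$. There is $a_0>0$ such that, for $a<a_0$ and $R\ge R_0:=2/\sin\alpha$,*

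$$
|C_a(f)|+|C_{a,R}(f)|\le C,\qquad|C_a(f)-C_{a,R}(f)|\le C/R .
$$

*The constant is independent of $a$ and $R$, and is uniform on compact subsets of $\{\operatorname{Re}m_1,\operatorname{Re}m_2>0\}$.*

*Proof.* Write $\|u\|_{(\varepsilon)}$ for the norm of the restriction of $u$ to $\{|z|_\infty\ge\varepsilon\}$, and write $S_m=(D+m)^{-1}$.

First take the $R_0$-field, $\Lambda=\mathbb L$ and the mass $M=m(R_0)$. We have $S(T,T')^*=\sigma_3S(T',T)\sigma_3$. So (4.4) with $k=2$ gives
$$\|t\,S_M\delta\|^2\le Ca\sum_T|T|e^{-c|T|}\le C.$$
If $Z\in\mathcal B$ acts on each row, then (4.4) with $k=4$, summed over three rows with weight $a^3$, gives $\|S_MZS_M\delta\|\le C\|Z\|$. The commutator $[D,\tilde y]$ involves only edges within rows. It is therefore such a $Z$, and it is bounded uniformly in $a$. Since $\tilde yS_M\delta=S_M[D,\tilde y]S_M\delta$, we obtain
$$\big\|\,|z|S_M\delta\big\|+\|S_M^2\delta\|\le C.$$
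For any $m$ with $\operatorname{Re}m>0$, the resolvent identity gives

$$
S_m\delta-S_M\delta=(M-m)\big(1+(M-m)S_m\big)S_M^2\delta .
$$

Hence, in the $R_0$-field and for $\Lambda=\mathbb L$,

$$
\|u_{\Lambda,m}\|_{(\varepsilon)}\le C_{\varepsilon,m}\qquad\text{for every }\varepsilon>0.
\tag{4.6}
$$

Next consider any field and any $\Lambda,\Lambda'\supset\Lambda_s$, with $a\le s/4$. Let $\chi$ be a $C/s$-Lipschitz function equal to $1$ on $\Lambda_{s/2}$ and to $0$ outside $\Lambda_{3s/4}$. Then $(D_{\Lambda'}+m)\chi u_{\Lambda,m}=\delta+[D,\chi]u_{\Lambda,m}$. By (2.1),

$$
\|u_{\Lambda',m}-\chi u_{\Lambda,m}\|\le\frac C{s\operatorname{Re}m}\,\|u_{\Lambda,m}\|_{(s/4)} .
\tag{4.7}
$$

With $s=\varepsilon\le1$, this transfers (4.6) from $\mathbb L$ to $\Lambda_1$. On $\Lambda_1$, the left side of (4.6) is the same for all fields exact there. A second use of (4.7) gives (4.6) for all such fields and all $\Lambda\supset\Lambda_1$, provided $a$ is small in terms of $\varepsilon$.

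By (3.3) and Cauchy–Schwarz, all the corresponding $C^\Lambda(f)$ are bounded. For large $s$, (4.7) also gives $|C^{\Lambda'}(f)-C^{\Lambda_s}(f)|\le C/s$ for every $\Lambda'\supset\Lambda_s$. Take $s=\frac R2\sin\alpha$. By Lemma 3.3, both $C_{a,R}(f)$ and $C_a(f)$ are within $C/s$ of the same number $C^{\Lambda_s}(f)$. ∎

### 4.4 Analyzing the $a\to0$ limit

Define

$$
\nu_R(dk)=\frac{1-\cos kR}{\pi k^2}\,dk,\qquad\mathcal L_Rf(p)=\int\big(f(p)-f(p-k)\big)\,\nu_R(dk).
$$

The Fourier transform of $\nu_R$ is $(R-|y|)_+$. So $\nu_R$ has mass $R$, and $\mathcal L_R$ is the Fourier multiplier $\min(|y|,R)$.

Fix $T>0$ and $P\in\mathbb R$. A **diagram** is a loop made of line 1, from time $T$ to time $0$, followed by line 2, from time $0$ to time $T$. It carries $2q$ vertices joined by $q$ non-crossing chords. Each chord has a time $s$, shared by its two ends, and a momentum $k$.

Let $t_j$ be the initial time minus the final time of the $j$th arc of the loop. The momentum $p_j$ of the arcs starts at $p$. It decreases by $k$ at the first end of a chord, increases by $k$ at the second end, and decreases by $P$ on passing to line 2. Writing $g_i$ for $g$ at mass $m_i$, the value of the diagram is

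$$
-\Big(-\frac\lambda2\Big)^q\int\frac{dp}{2\pi}\prod_{\rm chords}ds\,\nu_R(dk)\ \operatorname{tr}\Big[E_{11}\prod_{\text{line }1}g_1(t_j,p_j)\ E_{11}\prod_{\text{line }2}g_2(t_j,p_j)\Big].
\tag{4.8}
$$

**Proposition 4.4.** *After increasing $m(R)$, the following holds for $m_1,m_2\ge m(R)$. The sum $Y_R(T,P)$ of all diagrams converges absolutely. If $T_a\in a\mathbb Z$ and $T_a\to T>0$, then*

$$
b\sum_{y:\ T_a+iy\in\mathbb L}e^{-iPy}\,C_{a,R}(T_a+iy)\longrightarrow Y_R(T,P).
$$

*Proof.* The left side equals $-e^{iPT_a\cot\alpha}\,\mathcal T[\Gamma S_1(T_a,0)\Gamma S_2^P(0,T_a)]$. Expand it as in Proposition 4.2. The bounds there permit a termwise limit and give absolute convergence of the limiting series. By (4.5), partitions with a block of size at least three contribute $O(\sqrt a)$.

*Pairs.* Let $\tilde y\ge\tilde y'$, and put $v=\frac{a\lambda}2(rb-|\tilde y-\tilde y'|)_+$ and $v_0=\frac{a\lambda}2rb$. Then $U_t(\tilde y)=u'u$ and $U_t(\tilde y')=uu''$. Here $u,u',u''$ are freely independent, with times $v,\ v_0-v,\ v_0-v$. By (B1), the covariance of $U_t(\tilde y)^\varepsilon$ and $U_t(\tilde y')^{\varepsilon'}$ is $-ve^{-v_0}$ if $\varepsilon=\varepsilon'$, and $(e^v-1)e^{-v_0}$ otherwise.

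A pair of types $\varepsilon,\varepsilon'$ therefore convolves the enclosed symbol with the measure

$$
-\varepsilon\varepsilon'\,\frac{a\lambda}2\cdot\frac{b^2}{2\pi}\,\frac{1-\cos krb}{1-\cos kb}\,dk\qquad(|k|\le\pi/b),
$$

up to an error $O(a^2)$ in total variation. After division by $a$, this converges in total variation to $-\varepsilon\varepsilon'\frac\lambda2\nu_R$.

*Passing to the limit in one term.* Each block now carries one factor $a$, so the sums over times are Riemann sums. The chord momenta are tight by the convergence just noted, and the times are tight by (4.2). The loop momentum $p$ is tight by (4.2), because some arc has $|t_j|\ge T/(2n+2)$. The integrand is bounded, so we may insert (4.3).

The phases in (4.3) multiply to $e^{-iPT\cot\alpha}$ in the limit. Indeed, $\sum_jp_jt_j=PT$, since the two ends of each chord have the same time. This cancels the prefactor.

For almost every choice of times, $t_j\ne0$ on every arc except those joining the two ends of a single chord. Suppose we use $g(0,p)\sigma_1$ on these exceptional arcs as well. Since $\sum_\varepsilon\varepsilon\Pi^{-\varepsilon}=-\sigma_1$, summing over the types of a pair gives a minus sign and a factor $\sigma_1$ at each end. These factors cancel the $\sigma_1$ in (4.3), and $\sigma_1\Gamma=E_{11}$. This gives (4.8).

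*Contact terms.* On an exceptional arc, the true time argument is $a,0,0,-a$ for the types $++,\ +-,\ -+,\ --$ respectively. By (4.3), the omitted parts of the propagator are $\frac{\sigma_1}2,\frac12,\frac12,-\frac{\sigma_1}2$. Including the signs $-\varepsilon\varepsilon'$, they sum to

$$
\tfrac12\big(-\Pi^-\sigma_1\Pi^-+\Pi^-\Pi^++\Pi^+\Pi^-+\Pi^+\sigma_1\Pi^+\big)=\tfrac12 .
$$

The omitted part of such a pair is thus a scalar insertion with weight $+\frac{\lambda R}4\,ds$. By (4.1), a singleton summed over its two types is a scalar insertion with weight $-\frac{\lambda R}4\,ds$. Both insertions can occur in any position, so they cancel in the absolutely convergent limiting series. ∎

The last cancellation is the reason that no renormalization of the quark masses is needed.

## 5 Summing the diagrams

### 5.1 The gap equation

For a real function $\theta$, put $Q=\sigma_3\sin\theta+\sigma_1\cos\theta$. The choice $\theta^0=\arctan(p/m)$ gives $Q^0$. We seek $\theta$ and a scalar function $\omega$ with

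$$
h-\tfrac\lambda4\mathcal L_RQ=\omega Q .
\tag{5.1}
$$

Write $\Delta=\theta(p)-\theta(p-k)$. Taking components orthogonal and parallel to $Q(p)$ turns (5.1) into

$$
\omega^0\sin(\theta-\theta^0)+\frac\lambda4\int\sin\Delta\,d\nu_R=0,\qquad\omega=\omega^0\cos(\theta-\theta^0)-\frac\lambda4\int(1-\cos\Delta)\,d\nu_R .
\tag{5.2}
$$

Let $\mathcal X_j$ be the space of $C^1$ functions with finite norm $\sup_p\langle p\rangle^j(|f|+|f'|)$.

**Lemma 5.1.** *There is $m_*=m_*(\lambda)$ such that, for all $m>m_*$ and all $R$, equation (5.1) has a solution with*

$$
|\theta-\theta^0|+|\theta'|\le C\langle p\rangle^{-2},\qquad|p|+c\langle p\rangle^{-1}\le\omega\le|p|+C .
\tag{5.3}
$$

*The constants do not depend on $R$. For fixed $R$, the map $m\mapsto\theta-\theta^0\in\mathcal X_2$ is real analytic.*

*Proof.* Rescaling $p$ by $m$ replaces $R$ by $mR$. So we may take $m=1$ and replace $\lambda/4$ by $\epsilon=\lambda/(4m^2)$. For $\vartheta=\theta-\theta^0$, the first equation in (5.2) becomes

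$$
(\langle p\rangle+\epsilon\mathcal L_R)\vartheta=\langle p\rangle(\vartheta-\sin\vartheta)-\epsilon\mathcal L_R\theta^0+\epsilon\int(\Delta-\sin\Delta)\,d\nu_R .
\tag{5.4}
$$

The measure $\nu_R$ is even and at most $2\,dk/(\pi k^2)$. Splitting the integrals at $|k|=\langle p\rangle/2$ gives, uniformly in $R$ and for complex $\vartheta$ with $\|\vartheta\|_{\mathcal X_2}\le1$,

$$
|\mathcal L_R\theta^0|+|\mathcal L_R\langle p\rangle^{-2}|+\int|\Delta|^2d\nu_R\le C\langle p\rangle^{-1}.
\tag{5.5}
$$

We have $\langle p\rangle+\epsilon\mathcal L_R=(\langle p\rangle+\epsilon R)-\epsilon\,\nu_R*$. A Neumann series shows that this operator has a positivity-preserving inverse on $L^\infty$. For small $\epsilon$, (5.5) gives $(\langle p\rangle+\epsilon\mathcal L_R)\langle p\rangle^{-2}\ge\frac12\langle p\rangle^{-1}$. Hence, if $(\langle p\rangle+\epsilon\mathcal L_R)f=F$ and $|F|\le\langle p\rangle^{-1}$, then $|f|\le2\langle p\rangle^{-2}$.

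If $F$ is $C^1$, then so is $f$, because the density of $\nu_R$ has an integrable derivative. Applying the same bound to $(\langle p\rangle+\epsilon\mathcal L_R)f'=F'-\langle p\rangle'f$ shows that the inverse maps $\mathcal X_1$ to $\mathcal X_2$, with norm bounded independently of $R$ and $\epsilon$.

Note that $(\theta^0)'=\langle p\rangle^{-2}$. The derivative of the last integral in (5.4) is $\int(1-\cos\Delta)(\theta'(p)-\theta'(p-k))\,d\nu_R$. By (5.5), the right side of (5.4) is therefore a holomorphic map from the ball of radius $\varrho\le1$ in $\mathcal X_2$ to $\mathcal X_1$, bounded by $C(\varrho^3+\epsilon)$.

Choose $\varrho$ small and then $\epsilon$ small. By Cauchy's estimates, (5.4) is a fixed point equation for a contraction of the ball of radius $\varrho/2$. Its solution is real and satisfies $\|\vartheta\|_{\mathcal X_2}\le C\epsilon$. Then (5.2) and (5.5) give $|\omega-\langle p\rangle|\le C\epsilon\langle p\rangle^{-1}$. Since $\langle p\rangle-|p|\ge\frac12\langle p\rangle^{-1}$, we obtain (5.3).

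Return to the unscaled variables, with $R$ fixed. The left side of the first equation in (5.2) is an analytic map of $(m,\vartheta)$ into $\mathcal X_1$. Its derivative in $\vartheta$ at the solution is invertible, by the contraction estimate. The analytic implicit function theorem and local uniqueness give the last assertion. ∎

### 5.2 Rainbows and ladders

For $m_1,m_2>m_*$, let $\theta_i,\omega_i,Q_i$ be the corresponding solutions. Put $\beta_i=\frac\pi4-\frac{\theta_i}2$. The vectors $w_i^+=(\cos\beta_i,\sin\beta_i)^{\mathsf T}$ and $w_i^-=(\sin\beta_i,-\cos\beta_i)^{\mathsf T}$ satisfy $Q_iw_i^\pm=\pm w_i^\pm$.

Fix $P$ and use the measure $dp/2\pi$ on $\mathbb R$. Define an isometry $B:L^2(\mathbb R;\mathbb C^2)\to L^2(\mathbb R;M_2)$ by

$$
(B\phi)(p)=\phi_+(p)\,w_1^+(p)\,w_2^-(p-P)^{\mathsf T}+\phi_-(p)\,w_1^-(p)\,w_2^+(p-P)^{\mathsf T}.
$$

Let $J(\phi_+,\phi_-)=(\phi_+,-\phi_-)$, and put

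$$
L=\omega_1(p)+\omega_2(p-P)+\tfrac\lambda2B^*\mathcal L_RB,\qquad v=B^*E_{11},\qquad F_R(\eta,P)=\langle v,(L-i\eta J)^{-1}v\rangle .
\tag{5.6}
$$

Explicitly, $v=\big(\cos\beta_1(p)\sin\beta_2(p-P),\ \sin\beta_1(p)\cos\beta_2(p-P)\big)$. By (5.3), $\beta_i=\frac\pi2\mathbf 1_{p<0}+O(\langle p\rangle^{-1})$. Therefore

$$
\|v\|^2\le C\langle P\rangle,\qquad\|v-(\mathbf 1_{[0,P]},0)\|\le C\quad(P>0),\qquad\inf\operatorname{spec}L>\max(|P|,c).
\tag{5.7}
$$

In particular, $|F_R|\le C$ uniformly in $R$ and in real $\eta,P$. Let $\mathcal C_R$ be the tempered distribution with $\int e^{i\eta t-iPy}\,\mathcal C_R\,dt\,dy=F_R(\eta,P)$.

**Proposition 5.2.** *Let $R\ge R_0$, $m_1,m_2>m_*$ and $f\in C_c^\infty(\{t>0\})$. Then $C_{a,R}(f)\to\mathcal C_R(f)$ as $a\to0$.*

*Proof.* Suppose first that both masses are large in terms of $R$. By Proposition 4.4, we have
$$C_{a,R}(f)\to\int dT\,\frac{dP}{2\pi}\,Y_R(T,P)\int e^{iPy}f(T+iy)\,dy.$$
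Here dominated convergence applies by (4.4), because the discrete Fourier transforms of $f$ along rows are $O(\langle P\rangle^{-2})$ on $|P|\le\pi/b$. We now compute $Y_R$.

*Rainbows.* Let $G(t,p)$ be the sum of all non-crossing chord diagrams on a single line of mass $m$. Decomposing at the chord of the first vertex gives

$$
G(t)=g(t)-\int g(t-s)\,\Sigma\,G(s)\,ds,\qquad\Sigma=\tfrac\lambda2\,\nu_R*G(0,\cdot).
$$

We have $\|g\|\le1$ and $\int\sup_p\|g(t,p)\|\,dt\le2/m$. So the diagram series has $\|\Sigma\|_\infty\le C\lambda R\le m/4$. For any $\Sigma$ in the ball $\|\Sigma\|_\infty\le m/4$, the first equation determines $G$ by a Neumann series. The resulting map $\Sigma\mapsto\frac\lambda2\nu_R*G(0,\cdot)$ is $(4\lambda R/m)$-Lipschitz on that ball, so it has at most one fixed point there.

Take $\Sigma=\frac\lambda4\nu_R*Q$. By (5.1), $h+\Sigma=(\omega+\lambda R/4)Q$. The corresponding $G$ is the decaying fundamental solution of $\partial_t+h+\Sigma$. Its value at $t=0$ is the mean of its one-sided limits, since $G-g$ is continuous. Thus

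$$
G(t,p)=\tfrac12e^{-(\omega+\lambda R/4)|t|}(Q+\operatorname{sgn}t).
$$

Since $G(0,\cdot)=Q/2$, this $\Sigma$ is the fixed point.

*Ladders.* The chords joining line 1 to line 2 are linearly ordered. Between consecutive ones, each line carries an arbitrary single-line diagram. For $t\ne0$ and $Z\in L^2(\mathbb R;M_2)$,

$$
-G_1(t,p)\,Z(p)\,G_2(-t,p-P)=\big(B\,\mathsf G(t)B^*Z\big)(p),\qquad\mathsf G(t)=e^{-|t|\Omega}\,\frac{1+J\operatorname{sgn}t}2,
$$

where $\Omega=\omega_1(p)+\omega_2(p-P)+\lambda R/2$. For a diagram with $j$ chords between the lines, these $j+1$ minus signs cancel the corresponding signs in (4.8). With $\mathsf K=\frac\lambda2B^*(\nu_R*)B$, we get

$$
Y_R(T,P)=\sum_{j\ge0}\big\langle v,\big(\mathsf G*(\mathsf K\mathsf G)^{*j}\big)(T)\,v\big\rangle,
$$

where the convolutions are in time. The series converges in $L^1(\mathbb R,dT)$. We have $\int e^{i\eta t}\mathsf G(t)\,dt=(\Omega-i\eta J)^{-1}$ and $\Omega-\mathsf K=L$. So the Fourier transform of the series is $F_R$. This proves the proposition for large masses.

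*Continuation.* By Proposition 4.3 and Vitali's theorem, $C_{a,R}(f)$ converges to a holomorphic function on all of $\{\operatorname{Re}m_1,\operatorname{Re}m_2>0\}$. It remains to show that $\mathcal C_R(f)$ is real analytic on $(m_*,\infty)^2$.

By Lemma 5.1, the objects in (5.6) extend holomorphically to a complex neighborhood of any such pair of masses, with adjoints replaced by transposes. On a small neighborhood, $L$ changes by a bounded operator whose norm is small uniformly in $P$, and $\|v\|^2\le C\langle P\rangle$. Thus $F_R$ is holomorphic there and bounded by $C\langle P\rangle$. Integrating against the Fourier transform of $f$ preserves holomorphy. ∎

### 5.3 Removing the cutoff

By (5.3), there is a sequence $R\to\infty$ along which $\theta_1$ and $\theta_2$ converge uniformly. From now on $\theta_i$ denotes the limit. It is Lipschitz, and **it does not depend on $\alpha$**.

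By dominated convergence and the Riemann–Lebesgue lemma, $\omega_i$ converges pointwise. Its limit is given by (5.2) with $\nu_\infty=dk/(\pi k^2)$. The bounds (5.3) and (5.7) persist, with the derivative bound holding almost everywhere. Moreover,

$$
\omega_i(p)=|p|+\frac{m_i^2-\lambda/\pi}{2|p|}+o(|p|^{-1})\qquad(|p|\to\infty).
\tag{5.8}
$$

To see this, substitute $p-k=px$ in $\int(1-\cos\Delta)\,d\nu_\infty$. The range $|x-1|<1/2$ contributes $O(|p|^{-3})$. Elsewhere $1-\cos\Delta\to2\cdot\mathbf 1_{x<0}$ almost everywhere. So the integral is $(2+o(1))/(\pi|p|)$, which gives (5.8).

Define $B,L,v,F_\infty$ and $\mathcal C_\infty$ as before, with $\mathcal L_\infty$ the multiplier $|y|$. Now $L$ is defined as a form on $\{\phi\in H^{1/2}:\langle p\rangle^{1/2}\phi\in L^2\}$. This form is closed, because $B$ is a pointwise isometry with Lipschitz entries. The space $C_c^\infty$ is a core for it.

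**Proposition 5.3.** *For $m_1,m_2>m_*$ and $f\in C_c^\infty(\{t>0\})$, we have $C_a(f)\to\mathcal C_\infty(f)$ as $a\to0$.*

*Proof.* By Propositions 4.3 and 5.2 and the bound $|F_R|\le C$, it suffices to show that $F_R\to F_\infty$ pointwise along our sequence.

Let $\phi_R=(L_R-i\eta J)^{-1}v_R$, where the subscript marks the cut-off objects. Pairing the equation with $\phi_R$ and taking real parts bounds $\langle p\rangle^{1/2}\phi_R$ and $\mathcal L_R^{1/2}B_R\phi_R$ in $L^2$. Along a subsequence, $\phi_R\rightharpoonup\phi$. Since $B_R\to B$ uniformly, we have $\mathcal L_R^{1/2}B_R\phi_R\rightharpoonup\mathcal L_\infty^{1/2}B\phi$. Hence $\phi$ lies in the form domain.

Let $\psi\in C_c^\infty$. The functions $B_R\psi$ converge in $L^2$ and are bounded in $H^1$. So $\mathcal L_R^{1/2}B_R\psi\to\mathcal L_\infty^{1/2}B\psi$ strongly. Also $v_R\to v$ in $L^2$. We may therefore pass to the limit in the equation tested against $\psi$, obtaining $(L-i\eta J)\phi=v$. This determines $\phi$, by coercivity. Hence $F_R=\langle v_R,\phi_R\rangle\to F_\infty$. ∎

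## 6 Proof of the main theorem

In Sections 6.1 and 6.2 we assume $m_1,m_2>m_*$.

### 6.1 Rotation covariance

The operator $L^{-1/2}JL^{-1/2}$ is bounded, self-adjoint and injective. Let $\mu_P(dE)$ be $|E|$ times the spectral measure of its inverse in the vector $L^{-1/2}v$. Then

$$
\langle v,(L-\zeta J)^{-1}v\rangle=\int\frac{\mu_P(dE)}{|E|-\zeta\operatorname{sgn}E}
\tag{6.1}
$$

whenever $\zeta$ is imaginary or $|\zeta|\le|P|$. By (5.7), the measure $\mu_P$ is carried by $\{|E|>|P|\}$, and

$$
\int|E|^{-1}\mu_P(dE)=\langle v,L^{-1}v\rangle\le C .
\tag{6.2}
$$

It depends measurably on $P$, because $F_\infty$ does. Let $\mu=\mathbf 1_{E>0}\,\mu_P(dE)\,dP$. Inverting the Fourier transform in $\eta$ gives

$$
\mathcal C_\infty(t+iy)=\frac1{2\pi}\int e^{-tE+iPy}\,d\mu\qquad(t>0).
\tag{6.3}
$$

In particular, $\mathcal C_\infty$ is smooth on this half-plane.

**Proposition 6.1.** *There is a finite positive measure $\rho$ on $(0,\infty)$ such that, for almost every $P$,*

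$$
\mathbf 1_{E>0}\,\mu_P=\int\frac{(E_M+P)^2}{2E_M}\,\delta_{E_M}\ \rho(dM^2),\qquad E_M=\sqrt{P^2+M^2}.
\tag{6.4}
$$

*Proof.* Let $\xi\neq\pm1$ be a unit complex number. By Proposition 5.3 and (3.2), $C_a^{1,\xi}$ converges to $\mathcal C_\infty$ on $\{t>0\}$, and so does $C_a^{1,\bar\xi}$. Also by (3.2),
$$C_a^{1,\xi}(z)=C_a^{\xi,1}(z)=\xi^2\,C_a^{1,\bar\xi}(z/\xi).$$
Therefore $\mathcal C_\infty(z)=\xi^2\mathcal C_\infty(z/\xi)$ whenever $z$ and $z/\xi$ have positive real part. Differentiating at $\xi=1$ gives

$$
(t\partial_y-y\partial_t)\,\mathcal C_\infty=2i\,\mathcal C_\infty .
$$

Let $\mathfrak b=P\partial_E+E\partial_P$ be the generator of Lorentz boosts. It acts on $e^{-tE+iPy}$ as $i(t\partial_y-y\partial_t)$. So
$$\int(\mathfrak b+2)e^{-tE+iPy}\,d\mu=0\qquad(t>0,\ y\in\mathbb R).$$
The tempered distribution $(2-\mathfrak b)\mu$ is supported in the cone $E\ge|P|$. Its Fourier–Laplace transform is holomorphic on $\{\operatorname{Re}t>|\operatorname{Im}y|\}$ and vanishes at the real points of this tube. Hence $\mathfrak b\mu=2\mu$.

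Since $\mathfrak b(E+P)=E+P$, the measure $(E+P)^{-2}\mu$ is boost invariant on the open cone $E>|P|$, which carries $\mu$. In the coordinates given by $M^2=E^2-P^2$ and rapidity, it is therefore a product. That is, it equals $\rho(dM^2)\,dP/(2E_M)$, which is (6.4). For $P>0$, (6.2) shows that $\rho$ has mass at most $2C$. ∎

### 6.2 The infinite momentum limit

**Proposition 6.2.** *We have $\rho=\frac1{4\pi}\sum_nc_n^2\,\delta_{M_n^2}$.*

*Proof.* Fix $s>0$ and let $\zeta=\sqrt{P^2-s}$. We compute in two ways the limit, as $P\to+\infty$, of

$$
I(P)=\frac\pi{P^2}\,\langle v,(L-\zeta J)^{-1}v\rangle .
$$

*The spectral side.* By (6.2), negative energies contribute $O(1)$ to (6.1). So, for those $P$ for which (6.4) holds,

$$
I(P)=\pi\int\frac{(E_M+P)^2(E_M+\zeta)}{2E_MP^2\,(M^2+s)}\,\rho(dM^2)+O(P^{-2})\ \longrightarrow\ 4\pi\int\frac{\rho(dM^2)}{M^2+s}.
\tag{6.5}
$$

Dominated convergence applies because the integrand is at most $4/s+4/P^2$.

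*The variational side.* The form $L-\zeta J$ is positive. Hence
$$\langle v,(L-\zeta J)^{-1}v\rangle=\sup_\phi\big\{2\operatorname{Re}\langle v,\phi\rangle-\langle\phi,(L-\zeta J)\phi\rangle\big\}.$$
Substituting $\phi(p)=2P\psi(p/P)$ gives

$$
I(P)=\sup_\psi\Big\{2\operatorname{Re}\int v(Px)\cdot\psi(x)\,dx-\mathfrak q_P(\psi)\Big\}.
$$

Here, with $Z(x)=B(Px)\psi(x)$,

$$
\mathfrak q_P(\psi)=\sum_\pm\int\mathcal V_\pm|\psi_\pm|^2dx+\frac\lambda{2\pi}\iint_{\mathbb R^2}\frac{|Z(x)-Z(x')|^2}{(x-x')^2},\qquad\mathcal V_\pm=2P\big(\omega_1(Px)+\omega_2(Px-P)\mp\zeta\big).
$$

The estimates (5.3), (5.7) and (5.8) give the following facts as $P\to\infty$.

- We have $\mathcal V_-\ge2P^2$ and $\mathcal V_+\ge s+2P^2(|x|+|1-x|-1)$.
- Locally uniformly on $(0,1)$, $\mathcal V_+\to\mathcal V+s$, with $\mathcal V$ as in (2.2).
- In Lipschitz norm on compact subsets of $(0,1)$, $B(Px)(1,0)\to E_{11}$.
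- In $L^2(dx)$, $v(Px)\to(\mathbf 1_{[0,1]},0)$.

Testing with $\psi=(\phi,0)$ for $\phi\in C_c^\infty(0,1)$, and using (2.2), gives

$$
\liminf I(P)\ge\sup_\phi\Big\{2\operatorname{Re}\int\phi-\mathfrak q(\phi)-s\|\phi\|^2\Big\}=\langle1,(H+s)^{-1}1\rangle .
$$

For the reverse inequality, take a sequence realizing $\limsup I(P)$, and let $\psi_P$ be the maximizers. They satisfy $s\|\psi_P\|^2\le\mathfrak q_P(\psi_P)\le C\|\psi_P\|$. So $\mathfrak q_P(\psi_P)$ is bounded, and the corresponding $Z_P$ are bounded in $H^{1/2}(\mathbb R)$.

Along a subsequence, $Z_P$ converges in $L^2_{\rm loc}$ and almost everywhere. By the first and third facts, its limit is $\phi E_{11}$, where $\phi$ is supported in $[0,1]$, and $\psi_P\rightharpoonup(\phi,0)$ in $L^2$. Fatou's lemma gives $\liminf\mathfrak q_P(\psi_P)\ge\mathfrak q(\phi)+s\|\phi\|^2$. The linear term converges by the fourth fact. Hence $\limsup I(P)\le\langle1,(H+s)^{-1}1\rangle$.

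Comparing with (6.5), we find
$$4\pi\int\frac{\rho(dM^2)}{M^2+s}=\sum_n\frac{c_n^2}{M_n^2+s}\qquad\text{for all }s>0.$$
A finite measure is determined by its Stieltjes transform. ∎

### 6.3 Extension to all masses

*Proof of Theorem 2.1.* Part (1) is Proposition 3.1. For part (2), suppose first that $m_1,m_2>m_*$. For $t>0$,

$$
\int\frac{dP}{2\pi}\,\frac{(E_M+P)^2}{2E_M}\,e^{-tE_M+iPy}=(\partial_t+i\partial_y)^2\,\frac{K_0(M|z|)}{2\pi}=\frac z{\bar z}\,\frac{M^2K_2(M|z|)}{2\pi}.
$$

By (6.3) and Propositions 6.1 and 6.2, $\mathcal C_\infty=\mathcal C$ on $\{t>0\}$. Since $\mathcal C(\xi z)=\xi^2\mathcal C(z)$, Proposition 5.3 and (3.2) show that $C_a^{\xi_0,\xi_1}\to\mathcal C$ on each of the four half-planes $\{\pm z\cdot\xi_\mu>0\}$. These cover $\mathbb C\setminus\{0\}$, so a partition of unity proves (2) for these masses.

By Proposition 4.3 and Vitali's theorem, $C_a(f)$ then converges to a holomorphic function on all of $\{\operatorname{Re}m_1,\operatorname{Re}m_2>0\}$.

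For $|\arg m_i|<\pi/4$, the form (1.1) is bounded and coercive on a fixed form domain, and depends holomorphically on the masses. Thus $\langle1,(H+|k|^2)^{-1}1\rangle$ is holomorphic there, with modulus at most $1/\operatorname{Re}m_1^2$. By (1.3), $\int f\mathcal C$ extends holomorphically to this connected region.

The two holomorphic functions agree for real $m_1,m_2>m_*$. They therefore agree for all $m_1,m_2>0$. ∎

## 7 Properties of the spectrum

The properties of $H$ below are familiar from [tH74, CCG76, FT77], at varying levels of rigor. In particular, the first two identities in (7.1) go back to [CCG76]. We include proofs for our choice of domain.

**Lemma 7.1.** *The eigenvalues of $H$ are simple. If $m_1\ne m_2$, then $c_n\neq0$ for all $n$. If $m_1=m_2$, then $c_n\ne0$ exactly when $\phi_n$ is symmetric about $1/2$.*

*Proof.* Let $\phi\neq0$ be real with $H\phi=M^2\phi$, and let $w=x(1-x)$.

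*Integrability at the endpoints.* Put $\chi=\min(w^{-\varepsilon},j)$, where $0<\varepsilon\le1/2$ and $j\in\mathbb N$. Testing the equation against $\chi^2\phi$ gives

$$
\mathfrak q(\chi\phi)=M^2\|\chi\phi\|^2+\frac\lambda{2\pi}\iint_{[0,1]^2}\phi(x)\phi(x')\frac{(\chi(x)-\chi(x'))^2}{(x-x')^2}.
$$

Substitute $x=(1+\tanh u)/2$. Then $dx=2w\,du$ and $dx\,dx'/(x-x')^2=du\,du'/\sinh^2(u-u')$. The function $\log\chi$ is $2\varepsilon$-Lipschitz in $u$, so
$$(\chi(x)-\chi(x'))^2\le4\chi(x)\chi(x')\sinh^2\big(\varepsilon(u-u')\big).$$
By Young's inequality, the double integral is at most $C\varepsilon^2\int\chi^2\phi^2/w\le C\varepsilon^2\mathfrak q(\chi\phi)$. Also $\|\chi\phi\|^2\le\int\phi^2/w<\infty$. Taking $\varepsilon$ small and $j\to\infty$ gives $\int\phi^2w^{-1-2\varepsilon}<\infty$.

By Hölder's inequality, $\phi/w\in L^r$ for some $r>1$. By Sobolev embedding, $\phi\in L^q$ for all finite $q$.

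*Three identities.* Put $I_0=\int\phi$, $I_1=\int\phi/x$ and $I_2=\int\phi/(1-x)$. Let $\mathsf H$ be the Hilbert transform, with kernel $1/(\pi(x-x'))$, and let $\psi=\mathsf H\phi$ on $(0,1)$. By (2.2),
$$\lambda\psi'=(M^2-\mathcal V)\phi .$$
So $\psi$ is absolutely continuous on $[0,1]$. Since $(\psi+I_1/\pi)/x=\mathsf H(\phi/x)\in L^r$, we have $\psi(0)=-I_1/\pi$. Similarly, $\psi(1)=I_2/\pi$.

For $F=1,\ x,\ 1/x,\ 1/(1-x)$, the antisymmetry of $\mathsf H$ gives

$$
2\pi\int F\phi\psi=\iint\phi(x)\phi(x')\,\frac{F(x)-F(x')}{x-x'}=0,\ \ I_0^2,\ \ -I_1^2,\ \ I_2^2,
$$

respectively. Integrating the equation for $\psi'$ against $1$, $\psi$ and $x\psi$ now yields

$$
M^2I_0=m_1^2I_1+m_2^2I_2,\qquad m_1^2I_1^2=m_2^2I_2^2,\qquad\pi\lambda\int_0^1\psi^2=m_2^2I_2^2-M^2I_0^2 .
\tag{7.1}
$$

If $I_2=0$, the third identity gives $\psi=0$. Then $(M^2-\mathcal V)\phi=0$, so $\phi=0$. Thus the linear functional $I_2$ is injective on each eigenspace, which proves simplicity.

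The first two identities give $M^2I_0=m_2I_2(m_2\pm m_1)$, which is nonzero if $m_1\ne m_2$. If $m_1=m_2$, simplicity makes $\phi$ symmetric or antisymmetric. In the symmetric case $I_1=I_2$, so $I_0\ne0$. In the antisymmetric case $I_0=0$. ∎

**Lemma 7.2.** *We have $M_n^2/n\to\pi\lambda$.*

*Proof.* On functions supported in an interval of length $l$, the form $\langle\phi,|\nabla|\phi\rangle$ has $(l/\pi+o(1))s$ eigenvalues below $s$ [BG59]. Since $\mathcal V$ is bounded on $[\varepsilon,1-\varepsilon]$, the min-max principle shows that $H$ has at least $(1-2\varepsilon+o(1))s/(\pi\lambda)$ eigenvalues below $s$.

For the upper bound, take Lipschitz functions with $\chi_1^2+\chi_2^2+\chi_3^2=1$ on $[0,1]$, supported in $[0,2\varepsilon]$, $[\varepsilon,1-\varepsilon]$ and $[1-2\varepsilon,1]$. Then $\mathfrak q(\phi)\ge\sum_j\mathfrak q(\chi_j\phi)-C_\varepsilon\|\phi\|^2$. On the two end intervals, use $\mathfrak q(\phi)\ge c\langle\phi,|\nabla|\phi\rangle$. The number of eigenvalues below $s$ is then at most $(1+C\varepsilon+o(1))s/(\pi\lambda)$. Let $\varepsilon\to0$. ∎

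*Proof of Corollary 1.2.* Parts (1) and (3) follow from the two lemmas, since $\pi\lambda=2\pi\sigma$ and the space of symmetric functions is infinite dimensional.

For (2), we have $m_1^2/x+m_2^2/(1-x)\ge(m_1+m_2)^2$, with equality at one point only. So $M_0>m_1+m_2$. Since $\mathfrak q(|\phi|)\le\mathfrak q(\phi)$, we may take $\phi_0\ge0$, and then $c_0>0$. All terms of the sum in (1.2) are nonnegative, so the first one determines the decay rate.

Part (4) follows because $x^2K_2(x)\uparrow2$ as $x\downarrow0$, and $\sum_n c_n^2=1$. ∎

## 8 Open questions

**Question 8.1.** Can the limits $N\to\infty$ and $a\to0$ be exchanged? Proposition 4.2 uses the exponential bound on the number of planar diagrams, which is unavailable at finite $N$.

**Question 8.2.** Can one prove the predicted formulas for the scalar densities, and for three or more currents? The latter describe the splitting and joining of strings.

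**Question 8.3.** Is there a proof of (1.2) that works directly with the surfaces of [PPSY], and identifies $e^{-sH}$ as a transfer operator for the worldsheet?
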